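\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Patt}[1]{\mathcal{L}_D(#1)}
\newcommand{\Valid}[1]{\mathcal{V}(#1)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ret}{Ret}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Periodicity of Low Complexity Tilings\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study colorings of $\Z^d$, $d\geq 3$, defined by a set $P$ of allowed patterns on an $n_1\times\dots\times n_d$ box, where $n_1\leq\dots\leq n_d$. In the plane, Kari and Moutot proved that if at most $n_1n_2$ patterns admit a coloring, then they admit a periodic one. They find it in the orbit closure of any valid coloring, which is known to be impossible in higher dimensions. We prove that a periodic coloring exists nevertheless: if $|P|\leq n_1n_2n_3/(10^5d)^3$ and $P$ admits a coloring, then it admits one with $d-2$ independent periods. This bound is optimal up to the constant factor. We also construct, in every dimension, sets of $O(n^3)$ cubic patterns of side $n$ that admit colorings, none of which has a period. The least number of cubic patterns that enforces aperiodicity therefore has order $n^3$ in every dimension $d\geq 3$. In particular, the planar theorem holds up to a constant factor in dimension three and fails in all higher dimensions. The proof rests on a rigidity theorem for coverings of a normed space by cylinders.
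\end{abstract}

\section{Introduction}

A finite list of allowed local patterns can admit colorings of the grid $\Z^d$ and yet exclude every coloring that has a period. Such \emph{aperiodic} rules were found by Berger in the plane~\cite{berger}, and they also exist in space~\cite{culikkari}. They are the combinatorial models of quasicrystals. It is natural to ask how many patterns an aperiodic rule must allow, compared with the size of the window on which it is written.

In the plane, the answer is the area of the window, up to lower order terms. Kari and Moutot~\cite{karimoutot} proved that a rule allowing at most $nm$ patterns of size $n\times m$ is never aperiodic, and they built aperiodic rules with $nm+O(n+m)$ patterns. Their theorem belongs to the work on \emph{Nivat's conjecture}~\cite{nivat}, the assertion that every planar coloring with at most $nm$ such patterns is periodic. The same conclusion was obtained from the bounds $nm/144$, $nm/16$ and $nm/2$ in~\cite{ekm,quaszamboni,cyrkra}; see~\cite{collegaribaldi} for a recent account.

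Kari~\cite{karisurvey} asked what happens in higher dimensions. The algebraic decomposition of Kari and Szabados~\cite{kariszabados} is available there, but the statements about periodicity break down. Sander and Tijdeman~\cite{sandertijdeman} observed that two distant skew lines in $\Z^3$ form a non-periodic coloring with only $O(n^2)$ patterns of size $n\times n\times n$; see also Cassaigne~\cite{cassaigne}. Lagarias and Pleasants~\cite[Theorem~2.2]{lagariaspleasants} constructed a uniformly recurrent non-periodic coloring of $\Z^3$ that has $n^{2+o(1)}$ such patterns for infinitely many $n$. Its orbit closure contains no periodic coloring, so the intermediate theorem of~\cite{karimoutot} is false in $\Z^3$. Aperiodicity by a single translational tile~\cite{greenfeldtao} does not settle the question for boxes either, since the window is then the tile itself.

In this paper we determine the order of magnitude of the threshold in every dimension. A rule on $\Z^d$ that allows a small multiple of $n^3$ cubic patterns of side $n$, and admits a coloring, always admits one with $d-2$ independent periods (Corollary~\ref{cor:periodic}). A large multiple of $n^3$ patterns is enough to exclude all periods, whatever the dimension (Theorem~\ref{thm:construction}). So the exponent is $2$ in the plane and $3$ in \emph{every} higher dimension. In dimension three the threshold is the volume of the box, up to a constant, for all boxes with sides at least $2$. To our knowledge, no periodic coloring was previously known to arise from a cubic bound on a single window.

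The exponent $3$ is the one that Lagarias and Pleasants attach to $d-2$ periods in their conjecture on Delone sets~\cite[Conjecture~2.2]{lagariaspleasants}. They assume the bound at all large radii, because their examples show that a single radius does not force any period. Our result says that a single window does suffice if one asks only for some coloring that obeys the same local rules.

The proof begins with a pigeonhole argument producing short local periods, as in~\cite{ekm,quaszamboni}. The places where full periodicity fails then form walls and rods, and rods of different directions are too far apart to be seen in one window. If some region slightly larger than a window meets no wall or rod, we can copy it periodically. Otherwise, in the absence of walls, the neighborhoods of the rods cover space, while those of different directions barely overlap. The main step is to show that this forces all rods to be parallel to one hyperplane. The coloring is then a stack of layers, and we can close these up periodically one group at a time. The only earlier theorem that we use is Berger's, for the examples.

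\section{Preliminaries}

Throughout, $d\geq 3$ and $1\leq n_1\leq\dots\leq n_d$ are integers. We write $\llbracket n\rrbracket=\{0,\dots,n-1\}$ and
\[
D=\llbracket n_1\rrbracket\times\dots\times\llbracket n_d\rrbracket .
\]
The sets $x+D$ with $x\in\Z^d$ are the \emph{windows}. A subspace $U\subseteq\R^d$ is \emph{rational} if it is spanned by integer vectors, and we then put $U_\Z=U\cap\Z^d$. Subspaces and hyperplanes pass through the origin, and codimensions are taken in $\R^d$.

\subsection{Configurations and subshifts}

A \emph{configuration} is a coloring $c\in A^{\Z^d}$ over a finite alphabet $A$. A non-zero $u\in\Z^d$ is a \emph{period} of $c$ if $c_{x+u}=c_x$ for all $x$. The configuration is \emph{periodic} if it has a period, and \emph{fully periodic} if it has $d$ linearly independent periods. If $\Gamma$ is a subgroup of $\Z^d$ and $Y+\Gamma=Y\subseteq\Z^d$, we say that $c$ is \emph{$\Gamma$-periodic on $Y$} when $c_{x+\gamma}=c_x$ for all $x\in Y$ and $\gamma\in\Gamma$.

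Let $\Patt{c}\subseteq A^D$ be the set of patterns that $c$ shows in its windows. A set $P\subseteq A^D$ of allowed patterns defines the \emph{subshift of finite type} (SFT)
\[
\Valid{P}=\{c\in A^{\Z^d}\mid \Patt{c}\subseteq P\}.
\]
An SFT is \emph{aperiodic} if it is non-empty and none of its elements is periodic. This property is often called strong aperiodicity. The \emph{orbit closure} of $c$ is the closure of the set of its translates in the compact space $A^{\Z^d}$. We call $c$ \emph{uniformly recurrent} if all elements of its orbit closure have the same orbit closure.

\subsection{Geometric concepts}

We measure distances with the norm
\[
\|x\|=\max_i \frac{2|x_i|}{n_i}.
\]
A \emph{ball} $B(z,r)$ is a closed ball of this norm with an arbitrary center $z\in\R^d$. The box $D$ has diameter less than $2$ and lies in a ball of radius $1$. Conversely, the integer points of any ball of radius less than $1$ lie in one window. Linear forms carry the dual norm. If $\nu$ is a form of norm $1$, then $|\nu(x)|$ is the distance from $x$ to $\ker\nu$.

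We fix the constants
\[
\eta=2\cdot10^{-5},\qquad \delta=\eta/d,\qquad \rho=5\eta,\qquad \eps=50\eta=10^{-3},\qquad \kappa_d=(\delta/2)^3=(10^5d)^{-3}.
\]
A non-zero integer vector is \emph{short} if its norm is at most $\delta$. A \emph{crystal} is a configuration with $d$ linearly independent short periods.

Let $H$ be a rational hyperplane and $\nu$ a form of norm $1$ with kernel $H$. The cosets of $H_\Z$ in $\Z^d$ are the \emph{layers}, and the sets
\[
\Sigma_t=\{x\in\Z^d : |\nu(x)-t|\leq 3/5\},\qquad t\in\R,
\]
are the \emph{slabs}. A slab is thus more than half as thick as a window. We call $c$ \emph{laminated} if there are such an $H$, a finite set $\mathcal{U}$ of rational $(d-2)$-dimensional subspaces of $H$, and an integer $N\geq1$ with the following property: for every $t$ there is $U\in\mathcal U$ such that $c$ is $NU_\Z$-periodic on $\Sigma_t$.

\subsection{Wang tiles}

A \emph{Wang tile} is a unit square with a color on each side. A \emph{tiling} by a finite set $T$ of Wang tiles is an element of $T^{\Z^2}$ in which adjacent tiles agree on their common side. Berger~\cite{berger} proved that some set $T$ is \emph{aperiodic}, meaning that it has tilings and none of them has a period. He also proved that the existence of a tiling by a given set is undecidable.

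\section{Our results}

We state the main theorems here and derive their corollaries. The first theorem describes every configuration with few patterns.

\begin{theorem}\label{thm:structure}
Let $c\in A^{\Z^d}$ satisfy $|\Patt{c}|\leq\kappa_d\,n_1n_2n_3$. Then $c$ agrees with a crystal on some ball of radius $1+\eps$, or $c$ is laminated.
\end{theorem}

\noindent
Both alternatives lead to periodic configurations.

\begin{theorem}\label{thm:periodic}
Let $c\in A^{\Z^d}$ satisfy $|\Patt{c}|\leq\kappa_d\,n_1n_2n_3$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The orbit closure of $c$ contains a configuration with $d-2$ linearly independent periods.
\item[(b)] There is a fully periodic configuration $e$ with $\Patt{e}\subseteq\Patt{c}$.
\end{enumerate}
\end{theorem}

\noindent
Theorem~\ref{thm:structure} is proved in Sections~\ref{sec:local}--\ref{sec:lamination}, and Theorem~\ref{thm:periodic} in Section~\ref{sec:periodic}. The example of Lagarias and Pleasants shows that alternative (b) cannot be omitted.

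\begin{corollary}\label{cor:periodic}
Let $P\subseteq A^D$ with $|P|\leq\kappa_d\,n_1n_2n_3$. If $\Valid{P}\neq\emptyset$, then $\Valid{P}$ contains a configuration with $d-2$ linearly independent periods.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:periodic} to any $c\in\Valid{P}$. In both cases the configuration obtained has all its $D$-patterns in $\Patt{c}\subseteq P$.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $X\subseteq A^{\Z^d}$ be an aperiodic SFT defined by cubic patterns of side $n_0$. For every $n\geq n_0$, every $c\in X$ has more than $\kappa_d n^3$ cubic patterns of side $n$.
\end{corollary}
\begin{proof}
Let $D$ be the cube of side $n$. Then $c\in\Valid{\Patt{c}}\subseteq X$, and Corollary~\ref{cor:periodic} applies.
\end{proof}

\noindent
We also get a Nivat-type statement for configurations that are determined by their local rules.

\begin{corollary}\label{cor:minimal}
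Let $c$ be uniformly recurrent, with orbit closure $\Valid{\Patt{c}}$. If $|\Patt{c}|\leq\kappa_d\,n_1n_2n_3$, then $c$ has $d-2$ linearly independent periods.
\end{corollary}
\begin{proof}
Some $e$ in the orbit closure of $c$ has $d-2$ independent periods. By uniform recurrence $c$ is a limit of translates of $e$, so it has the same periods.
\end{proof}

The last theorem, proved in Section~\ref{sec:stretching}, gives the matching examples.

\begin{theorem}\label{thm:construction}
There is an absolute constant $C$ with the following property. Let $n_1\geq2$ and $3\leq k\leq d$. Over an alphabet depending only on $k$, there is a set $P$ of at most $Ck\,n_1n_2n_k$ patterns of shape $D$ such that $\Valid{P}\neq\emptyset$ and every period $u$ of every element of $\Valid{P}$ satisfies $u_1=\dots=u_k=0$.
\end{theorem}

\noindent
For $k=3$ no valid configuration has $d-2$ independent periods. Hence the bound in Corollary~\ref{cor:periodic} is optimal up to the constant factor, for every box with $n_1\geq2$. Let $\mu(D)$ be the least size of a set $P$ of $D$-patterns, over any finite alphabet, for which $\Valid{P}$ is aperiodic.

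\begin{corollary}\label{cor:threshold}
If $n_1\geq2$, then $\kappa_d\,n_1n_2n_3<\mu(D)\leq Cd\,n_1n_2n_d$. In particular:
\begin{enumerate}
\item[(a)] for $d=3$, the number $\mu(D)$ has order $|D|$, uniformly over all such boxes;
\item[(b)] for every fixed $d\geq3$ and the cube $D$ of side $n$, the number $\mu(D)$ has order $n^3$;
\item[(c)] for every $d\geq4$ and every large cube $D$, some aperiodic SFT is defined by fewer than $|D|$ allowed $D$-patterns.
\end{enumerate}
\end{corollary}
\begin{proof}
Combine Corollary~\ref{cor:periodic} with the case $k=d$ of Theorem~\ref{thm:construction}.
\end{proof}

\section{Following local periods}\label{sec:local}

In this section we fix a configuration $c$ with $|\Patt{c}|\leq\kappa_d\,n_1n_2n_3$, and we show that its defects extend along subspaces of codimension at most two.

A short vector $h$ is a \emph{local period} of a ball $S$ if $c_x=c_{x+h}$ whenever $x$ and $x+h$ are integer points of $S$. Let $\Per(S)\subseteq\R^d$ be the subspace spanned by the local periods of $S$. We call $S$ \emph{regular} if $\Per(S)=\R^d$, and \emph{singular} otherwise.

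For each $S$, fix a basis of $\Per(S)$ made of local periods, and let $\Lambda(S)$ be the group that it generates. Rounding coefficients shows that
\begin{equation}\label{eq:round}
\text{every point of $\Per(S)$ is within $d\delta/2=\eta/2$ of $\Lambda(S)$.}
\end{equation}
There are finitely many short vectors. So only finitely many subspaces $\Per(S)$ occur, and we can fix $N\geq1$ with $N\Per(S)_\Z\subseteq\Lambda(S)$ for all $S$.

The next lemma is the only place where the number of patterns is used.

\begin{lemma}\label{lem:codim}
If a ball $S$ has radius at most $1-\eta$, then $\Per(S)$ has codimension at most $2$.
\end{lemma}
\begin{proof}
Otherwise there are three coordinate axes, with indices $i,j,k$, whose span $E$ meets $\Per(S)$ only in $0$. Let $Q$ be the set of integer points $q\in E$ with $0\leq q_l\leq\delta n_l/2$ for $l=i,j,k$. Then
\[
|Q|>(\delta/2)^3n_in_jn_k\geq|\Patt{c}|.
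\]
Write $S=B(z,r)$ and choose a window $W$ containing the integer points of $B(z,r+\delta)$. Two distinct $q,q'\in Q$ satisfy $c_{y+q}=c_{y+q'}$ for all $y\in W$. If $x$ is an integer point of $S$, then $x-q\in W$, so $c_x=c_{x+q'-q}$. Thus the short vector $q'-q\in E$ is a local period of $S$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:path}
Let $h_1,\dots,h_k$ be local periods of $B(z,r)$. If $x,y$ are integer points of $B(z,r-k\delta)$ and $y-x\in\Z h_1+\dots+\Z h_k$, then $c_x=c_y$.
\end{lemma}
\begin{proof}
After changing signs, write $y-x=\sum m_ih_i$ with all $m_i\geq0$. As $\tau$ increases from $0$ to $1$, the point $x+\sum\lfloor\tau m_i\rfloor h_i$ moves from $x$ to $y$ by steps $h_i$; we perform simultaneous steps one after another. Each point visited is within $k\delta$ of the segment $[x,y]$, so it lies in $B(z,r)$. No step changes the color.
\end{proof}

Local periods can be continued from ball to ball, in the spirit of the theorem of Fine and Wilf~\cite{finewilf}.

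\begin{lemma}\label{lem:continue}
\leavevmode
\begin{enumerate}
\item[(a)] Let $S$ be a ball such that $B(z,\rho)$ is regular for every $z\in S$. Then $c$ agrees with a crystal on $S$. In particular, $S$ is regular.
\item[(b)] Let $U$ be a rational subspace and $x_0\in\Z^d$. If $U\subseteq\Per(B(z,\rho))$ for every $z\in x_0+U$, then $c$ is $NU_\Z$-periodic on $x_0+U_\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a) put $U=\R^d$, $x_0=0$ and $Z=S$. In case (b) put $Z=x_0+U$. For $z\in Z$ write $\Lambda_z=\Lambda(B(z,\rho))$. Given $y\in x_0+U_\Z$, by \eqref{eq:round} there is $x\in y+\Lambda_z$ with $\|x-z\|\leq\eta$. Put $e^z_y=c_x$.

Suppose that $z,z'\in Z$ satisfy $\|z-z'\|\leq\eta$, and let $x,x'$ be points chosen in this way for the same $y$. Both lie in $B(z,2\eta)$, and $x-x'\in\Lambda_z+\Lambda_{z'}$. This group is generated by at most $2d$ local periods of $B(z,4\eta)$, because that ball lies in both $B(z,\rho)$ and $B(z',\rho)$. Lemma~\ref{lem:path} gives $c_x=c_{x'}$.

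Taking $z=z'$, we see that $e^z$ is well defined and $(\Lambda_z\cap U)$-periodic. Since $Z$ is convex, we also see that $e^z$ does not depend on $z$. Finally $e^y_y=c_y$ for every integer point $y\in Z$. Both claims follow.
\end{proof}

We now look at the places where the pattern in a ball occurs again. Define the set of \emph{returns} of a ball $S$ by
\[
\Ret(S)=\{t\in\Per(S)_\Z \mid c_{x+t}=c_x\text{ for all }x\in S\cap\Z^d\}.
\]
It contains $0$. The following facts are immediate, and we use them without further mention:
\begin{itemize}
\item if $S_0\subseteq S$, then $\Per(S)\subseteq\Per(S_0)$ and $\Ret(S)\subseteq\Ret(S_0)$;
\item if $t\in\Ret(S)$, then $\Per(S+t)=\Per(S)$ and $\Ret(S+t)=\Ret(S)-t$.
\end{itemize}
We say that $S$ \emph{runs along} a subspace $U$ if every point of $U$ is within $\eta$ of $\Ret(S)$. This implies $U\subseteq\Per(S)$. We call $S$ a \emph{wall} if $\Per(S)$ is a hyperplane and each of its points is within $2\eta$ of $\Ret(S)$. For $t\in\Ret(S)$, the ball $S+t$ is a wall if and only if $S$ is.

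For $S=B(z,r)$ put $S^+=B(z,r+3\eta)$. A return $t$ of $S$ is \emph{blocked} if $\Per(S^++t)$ is a proper subspace of $\Per(S)$. Consider the non-empty closed set
\[
Y(S)=\{y\in\Per(S)\mid \dist(y,\Ret(S))\leq\eta/2\}.
\]

\begin{lemma}\label{lem:blocked}
Every boundary point of $Y(S)$, relative to $\Per(S)$, is within $\eta/2$ of a blocked return. If $S$ has radius at most $1-4\eta$ and $\Per(S)$ has codimension $2$, then $Y(S)=\Per(S)$.
\end{lemma}
\begin{proof}
Let $t$ be a return that is not blocked, and let $y\in\Per(S)$ satisfy $\|y-t\|\leq\eta$. By \eqref{eq:round} there is $\lambda\in\Lambda(S^++t)$ with $\|y-t-\lambda\|\leq\eta/2$, so $\|\lambda\|\leq 2\eta$. For each integer point $x\in S+t$, both $x$ and $x+\lambda$ lie in $B(z+t,r+2\eta)$. Lemma~\ref{lem:path}, applied to $S^++t$, gives $c_{x+\lambda}=c_x$. Hence $t+\lambda\in\Ret(S)$ and $y\in Y(S)$. So all points of $\Per(S)$ within $\eta/2$ of $t$ are interior to $Y(S)$. This proves the first claim.

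In the situation of the second claim, Lemma~\ref{lem:codim} shows that no return is blocked. Then $Y(S)$ is open and closed in $\Per(S)$.
\end{proof}

\begin{lemma}\label{lem:axis}
Let $S$ be a singular ball of radius $r\leq1-7\eta$ that is not a wall. Then $S$ runs along exactly one subspace $U$ of codimension $2$, which we call its \emph{axis}. All balls $S+t$ with $t\in\Ret(S)$ have the same axis. Moreover, $U=\Per(S')$ for some ball $S'$ of radius at most $r+3\eta$.
\end{lemma}
\begin{proof}
If $\Per(S)$ has codimension $2$, everything follows from Lemma~\ref{lem:blocked}, with $U=\Per(S)$. So assume that $\Per(S)$ is a hyperplane, and write $S=B(z,r)$. As $S$ is not a wall, $Y(S)\neq\Per(S)$, and blocked returns exist.

For a blocked return $t$, the space $U_t=\Per(S^++t)$ has codimension $2$ by Lemma~\ref{lem:codim}. By Lemma~\ref{lem:blocked}, each of its points is within $\eta/2$ of $\Ret(S^++t)\subseteq\Ret(S)-t$. Therefore
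\begin{equation}\label{eq:flat}
t+U_t\subseteq Y(S).
\end{equation}

We claim that $U_t$ does not depend on $t$. If $U_t\neq U_{t'}$, then $U_t+U_{t'}=\Per(S)$, so $t+U_t$ and $t'+U_{t'}$ have a common point $y$. We can translate $S^++t$ and $S^++t'$ by returns of their own so that both centers come within $\eta/2$ of $z+y$. Both translates lie in $B(z+y,r+4\eta)$. The local periods of this ball then lie in $U_t\cap U_{t'}$, which has codimension $3$. This contradicts Lemma~\ref{lem:codim}. Let $U$ be the common value of the spaces $U_t$.

Now let $t_0\in\Ret(S)$ be arbitrary. The connected set $t_0+U$ meets $Y(S)$, so it either lies in $Y(S)$ or contains a boundary point of $Y(S)$. In the second case it passes within $\eta/2$ of a blocked return $t$, so each of its points is within $\eta/2$ of $t+U$. By \eqref{eq:flat}, in both cases every point of $t_0+U$ is within $\eta$ of $\Ret(S)$. Thus $S+t_0$ runs along $U$.

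It remains to prove uniqueness. Suppose that $S$ also runs along $U'\neq U$ of codimension $2$. Every point of $\Per(S)$ can be written $u'+u$ with $u'\in U'$ and $u\in U$. Here $u'$ is within $\eta$ of some $t_0\in\Ret(S)$, and $t_0+u$ is within $\eta$ of $\Ret(S)$. So $S$ is a wall, a contradiction.
\end{proof}

\section{Covering space with cylinders}\label{sec:cylinders}

Three perpendicular families of square prisms can be packed in $\R^3$ without overlaps, as in the example of~\cite{lagariaspleasants}, but they leave cubic holes. In this section we show that holes are unavoidable unless all directions lie in one hyperplane. The statement allows a small error $\eps=10^{-3}$. It is essential that this error does not depend on the angles between the directions, which may be arbitrarily small.

\begin{proposition}\label{prop:cylinders}
Let $\R^d$ carry any norm, and let $\mathcal A$ be a finite set of subspaces of codimension $2$. For $U\in\mathcal A$, let $F_U$ be a non-empty set with $F_U+U=F_U$, and put $f_U(x)=\dist(x,F_U)$. Assume that
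\begin{enumerate}
\item[(i)] $\|a-b\|\geq2-\eps$ whenever $a\in F_V$, $b\in F_W$ and $V\neq W$;
\item[(ii)] for every $x\in\R^d$ there is $U\in\mathcal A$ with $f_U(x)\leq1+\eps$.
\end{enumerate}
Then some hyperplane contains all members of $\mathcal A$.
\end{proposition}

For the rest of the section, suppose that no hyperplane contains all members of $\mathcal A$. In particular $|\mathcal A|\geq2$. We may assume that the sets $F_U$ are closed. We write $\|x\|_V=\dist(x,V)$, so that $|\phi(x)|\leq\|x\|_V$ for every form $\phi$ of norm $1$ that vanishes on $V$.

Let $a\in F_V$ and $b\in F_W$ with $V\neq W$. By (i), the vector $b-a$ is at distance at least $2-\eps$ from $V+W$. So $V+W$ is a hyperplane, and there is a form $\phi$ of norm $1$ with kernel $V+W$ and $\phi(b-a)\geq2-\eps$. We call it the \emph{separating form} of $(a,b)$. For every point $q$ it satisfies
\begin{equation}\label{eq:sep}
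\phi(q-a)\geq2-\eps-\|q-b\|,\qquad \phi(b-q)\geq2-\eps-\|q-a\|.
\end{equation}

The first lemma says that the boundary of one family cannot be lined entirely by a single other family.

\begin{lemma}\label{lem:third}
Suppose that $f_V(p)>1+\eps$ and $f_W(p)\leq1+\eps$. Then there are $q\in p+V$ and $U\in\mathcal A\setminus\{V,W\}$ such that $f_W(q)\leq1+\eps$ and $f_U(q)\leq1+\eps$.
\end{lemma}
\begin{proof}
The function $f_V$ is constant on $p+V$. By (ii), the closed sets $C_U=\{x\mid f_U(x)\leq1+\eps\}$ with $U\neq V$ cover $p+V$.

If $p+V$ were contained in $C_W$, then so would be $p+V+W$. Some $U\in\mathcal A$ is not contained in the hyperplane $V+W$, and $F_U$ then meets $p+V+W$. This contradicts (i). Hence $C_W$ meets the connected set $p+V$ without containing it. It must therefore meet another of the finitely many sets $C_U$ at a point of $p+V$.
\end{proof}

An ordered pair $(V,W)$ of distinct members of $\mathcal A$ is a \emph{flat contact} if there are $a\in F_V$, $b\in F_W$ and $x,y\in\R^d$ such that
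\[
\|x-a\|,\ \|y-a\|,\ \|x-b\|,\ \|y-b\|\ \leq\ 1+2\eps
\qquad\text{and}\qquad \|x-y\|_V\geq 2/5 .
\]
Informally, the two cylinders touch along a segment that is transverse to $V$.

\begin{lemma}\label{lem:contact}
There is a flat contact.
\end{lemma}
\begin{proof}
Take any $V\in\mathcal A$. By (i) and continuity, some point $p$ has $f_V(p)=1+2\eps$. By (ii), some $W$ has $f_W(p)\leq1+\eps$. Lemma~\ref{lem:third} gives a third subspace $U$, a point $q$, and points $a\in F_V$, $b\in F_W$, $g\in F_U$, all within $1+2\eps$ of $q$.

Let $\phi$ be the separating form of $(a,g)$, and put $m=(a+b)/2$ and $m'=(b+g)/2$. Then $\phi(m'-m)\geq1-\eps/2$, so $|\phi(m-q)|\geq2/5$ or $|\phi(m'-q)|\geq2/5$. In the first case the points $a,b,q,m$ show that $(V,W)$ is a flat contact. In the second case the points $g,b,q,m'$ show that $(U,W)$ is one.
\end{proof}

For distinct $V,W\in\mathcal A$, we measure the angle between them by
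\[
\theta(V,W)=\max\{\|w\|_V : w\in W,\ \|w\|\leq1\}>0 .
\]

\begin{lemma}\label{lem:descent}
If $(V,W)$ is a flat contact, then there is a flat contact $(U,W)$ with $\theta(U,W)\leq\theta(V,W)/2$.
\end{lemma}
\begin{proof}
Let $a,b,x,y$ be as in the definition. We find a third family at the middle of the contact, show that it is almost parallel to the contact, and deduce that it is very close in direction to $W$.

\medskip\noindent\emph{A third family.}
The midpoint $p_0=(x+y)/2$ is within $1+2\eps$ of both $a$ and $b$, so $\|p_0-b\|\geq1-3\eps$ by (i). Let $p$ be the point of the segment $[p_0,b]$ at distance $5\eps$ from $p_0$. Then $\|p-b\|\leq1-3\eps$ and $\|p-a\|\leq1+7\eps$. By (i), $f_V(p)\geq1+2\eps$.

Lemma~\ref{lem:third} gives $q\in p+V$, a subspace $U\neq V,W$, and points $b'\in F_W$ and $g\in F_U$ within $1+\eps$ of $q$. The point $a'=a+q-p$ lies in $F_V$ and is within $1+7\eps$ of $q$. Let $\phi$, $\phi'$ and $\psi$ be the separating forms of $(a',b')$, $(a',g)$ and $(b',g)$, respectively. By \eqref{eq:sep},
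\begin{equation}\label{eq:junction}
\begin{gathered}
\phi(q-a'),\ \phi'(q-a')\geq1-2\eps,\qquad \phi(b'-q),\ \phi'(g-q)\geq1-8\eps,\\
\psi(b'-q)<0<\psi(g-q).
\end{gathered}
\end{equation}

\medskip\noindent\emph{The forms $\phi$ and $\phi'$ are close.}
Put $v_1=p_0-a$ and $v_2=(x-y)/2$. Then $\|v_1\pm v_2\|\leq1+2\eps$ and $\|v_2\|_V\geq1/5$. Let $\chi$ be either $\phi$ or $\phi'$. Since $p-a=q-a'$, we get $\chi(v_1)\geq1-7\eps$ from \eqref{eq:junction}. Also $\chi(v_1)+|\chi(v_2)|\leq1+2\eps$. Hence
\begin{equation}\label{eq:values}
1-7\eps\leq\chi(v_1)\leq1+2\eps,\qquad|\chi(v_2)|\leq9\eps .
\end{equation}
Let $z\in\alpha v_1+\beta v_2+V$ and $s=\|z\|_V$. Applying $\phi$, and then the triangle inequality, gives
\[
s\geq(1-7\eps)|\alpha|-9\eps|\beta|,\qquad s\geq|\beta|/5-(1+2\eps)|\alpha| .
\]
With $\eps=10^{-3}$, these inequalities imply $|\alpha|\leq1.2\,s$ and $|\beta|\leq11\,s$. In particular $v_1,v_2$ form a basis of the plane $\R^d/V$. Both forms vanish on $V$, so \eqref{eq:values} yields
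\begin{equation}\label{eq:close}
|\phi(z)-\phi'(z)|\leq(9\cdot1.2+18\cdot11)\,\eps\,\|z\|_V\leq\tfrac14\|z\|_V\qquad\text{for all }z\in\R^d .
\end{equation}

\medskip\noindent\emph{The new contact.}
By \eqref{eq:junction} and \eqref{eq:close}, we have $\phi'(b'-q)\geq1-8\eps-(1+\eps)/4>0.7$, and also $\phi'(g-q)>0.7$. So every vector $k$ on the segment from $b'-q$ to $g-q$ satisfies
\[
\|k\|\leq1+\eps,\qquad \phi'(k)>0.7 .
\]
Since $\phi'$ vanishes on $U$, the midpoint $m=(b'+g)/2$ has $\|m-q\|_U>0.7$. The points $g,b',q,m$ show that $(U,W)$ is a flat contact.

\medskip\noindent\emph{The new angle.}
By \eqref{eq:junction} we can choose $k$ on the same segment with $\psi(k)=0$. As $\phi'(k)\neq0$, the forms $\psi$ and $\phi'$ are independent. Both vanish on $U$, so $U=\ker\psi\cap\ker\phi'$.

Let $w\in W$ with $\|w\|\leq1$. Then $\phi(w)=\psi(w)=0$, and \eqref{eq:close} gives $|\phi'(w)|\leq\theta(V,W)/4$. The vector $w-(\phi'(w)/\phi'(k))\,k$ lies in $U$. Consequently
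\[
\|w\|_U\leq\frac{\theta(V,W)}{4}\cdot\frac{1+\eps}{0.7}\leq\frac{\theta(V,W)}{2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cylinders}]
By Lemma~\ref{lem:contact} and the finiteness of $\mathcal A$, there is a flat contact that minimizes $\theta$. This contradicts Lemma~\ref{lem:descent}.
\end{proof}

\section{Laminating low complexity configurations}\label{sec:lamination}

We now prove Theorem~\ref{thm:structure}. Let $c$ be as in Section~\ref{sec:local}, and assume that $c$ does not agree with a crystal on any ball of radius $1+\eps$. We call the balls of radius $\rho$ \emph{small}.

\begin{proposition}\label{prop:hyperplane}
There is a rational hyperplane $H$ such that $\Per(S)\subseteq H$ whenever $S$ has radius at most $9/10$ and $\Per(S)$ has codimension $2$.
\end{proposition}
\begin{proof}
Let $S=B(z,r)$ denote any ball of this kind.

\medskip\noindent\emph{Case 1: some small ball $S_0=B(z_0,\rho)$ is a wall.}
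Take $H=\Per(S_0)$. If $\Per(S)\not\subseteq H$, then $z+\Per(S)$ and $z_0+H$ have a common point $y$. By Lemma~\ref{lem:blocked} and the definition of a wall, we can translate $S$ and $S_0$ by returns so that both centers come within $2\eta$ of $y$. Both translates lie in $B(y,0.95)$. The local periods of this ball then lie in $\Per(S)\cap H$, which has codimension $3$. This contradicts Lemma~\ref{lem:codim}.

\medskip\noindent\emph{Case 2: no small ball is a wall.}
Every singular small ball has an axis, by Lemma~\ref{lem:axis}. Let $\mathcal A$ be the set of these axes. It is finite and its members are rational. For $U\in\mathcal A$, let $F_U$ be the union of the sets $x+U$ over all $x$ such that $B(x,\rho)$ is singular with axis $U$.

We check the hypotheses of Proposition~\ref{prop:cylinders}. By our assumption on $c$ and Lemma~\ref{lem:continue}(a), every ball of radius $1+\eps$ contains the center of a singular small ball. This gives (ii).

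For (i), let $a\in F_V$ and $b\in F_W$ satisfy $\|a-b\|<2-\eps$. By Lemma~\ref{lem:axis} there are singular small balls $S_1$ and $S_2$, with axes $V$ and $W$, whose centers are within $\eta$ of $a$ and $b$, respectively. Both lie in the ball $S_3$ with center $(a+b)/2$ and radius
\[
1-\eps/2+\eta+\rho=1-19\eta .
\]
So $S_3$ is singular. If it were a wall, we would have $\Per(S_3)=\Per(S_1)$ and $\Ret(S_3)\subseteq\Ret(S_1)$, and $S_1$ would be a wall too. Hence $S_3$ has an axis. The smaller balls $S_1$ and $S_2$ run along it as well, so $V=W$ by the uniqueness of axes. This proves (i).

By Proposition~\ref{prop:cylinders}, the members of $\mathcal A$ span a proper rational subspace. Let $H$ be a rational hyperplane containing it.

By Lemma~\ref{lem:continue}(a), the singular ball $S$ contains the center of a singular small ball $S_0$. The ball $S'=B(z,r+\rho)$ contains both $S$ and $S_0$. Lemma~\ref{lem:codim} gives $\Per(S')=\Per(S)$, and $S'$ runs along this space by Lemma~\ref{lem:blocked}. Therefore so does $S_0$. Thus $\Per(S)$ is the axis of $S_0$, and it lies in $H$.
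\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $H$ be given by Proposition~\ref{prop:hyperplane}, and let $\nu$ be a form of norm $1$ with kernel $H$. By that proposition and Lemma~\ref{lem:codim},
\begin{equation}\label{eq:trace}
\Per(S)\cap H\text{ has codimension at most $2$ for every ball $S$ of radius at most }9/10 .
\end{equation}
Let $\mathcal U$ consist of those spaces $\Per(S)\cap H$ that have codimension $2$, together with one arbitrary rational $(d-2)$-dimensional subspace of $H$. This set is finite.

For $z\in\R^d$ put $S_z=B(z,2/3)$. Call $z$ \emph{active} if $H\not\subseteq\Per(S_z)$. In that case $U_z=\Per(S_z)\cap H$ belongs to $\mathcal U$, and we claim that every point of $U_z$ is within $2\eta$ of $\Ret(S_z)$. This is clear if $S_z$ is a wall. Otherwise $S_z$ has an axis, which lies in $\Per(S_z)$. By the last assertion of Lemma~\ref{lem:axis} and by Proposition~\ref{prop:hyperplane}, the axis also lies in $H$. So it equals $U_z$, and the claim follows.

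Fix $t\in\R$, and let $z,z'$ be active points with $\nu(z)=\nu(z')=t$. Suppose that $U_z\neq U_{z'}$. Then $U_z+U_{z'}=H$, so $z+U_z$ and $z'+U_{z'}$ have a common point $y$. By the claim, translates of $S_z$ and $S_{z'}$ by returns lie in $S=B(y,2/3+2\eta)$. Hence $\Per(S)\cap H\subseteq U_z\cap U_{z'}$, contrary to \eqref{eq:trace}.

It follows that there is $U\in\mathcal U$ with $U\subseteq\Per(S_z)$ for \emph{all} $z$ with $\nu(z)=t$, active or not. Let $x\in\Sigma_t$ and $y\in x+U$. Then $y$ is within $3/5$ of some $z$ with $\nu(z)=t$. So $B(y,\rho)\subseteq S_z$, and $U\subseteq\Per(B(y,\rho))$. By Lemma~\ref{lem:continue}(b), $c$ is $NU_\Z$-periodic on $x+U_\Z$. Thus $c$ is $NU_\Z$-periodic on $\Sigma_t$, and $c$ is laminated.
\end{proof}

\section{Closing up the layers}\label{sec:periodic}

In this section we prove Theorem~\ref{thm:periodic}. We use the standard fact that a bi-infinite path in a finite graph contains a cycle, in the following form.

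\begin{lemma}\label{lem:closing}
Let $U\subseteq W$ be rational subspaces with $\dim W=\dim U+1$, and let $L,Q\geq1$ be integers. There is an integer $J\geq 1$, depending only on these data and on $A$ and $D$, with the following property. Let $R\subseteq\Z^d$ be a union of at most $L$ cosets of $W_\Z$, and let $c$ be $QU_\Z$-periodic on $R$. Then there is a $JQW_\Z$-periodic coloring $c'$ of $R$ such that, for every window $x+D$, some $\gamma\in QW_\Z$ satisfies
\[
c'_y=c_{y+\gamma}\qquad\text{for all }y\in(x+D)\cap R .
\]
\end{lemma}
\begin{proof}
A basis of $U_\Z$ extends to a basis of $W_\Z$, and then to one of $\Z^d$. So we can choose $g$ with $W_\Z=U_\Z\oplus\Z g$, and a homomorphism $\ell:\Z^d\to\Z$ that vanishes on $U_\Z$ and has $\ell(g)=1$. Choose an integer $K$ larger than $|\ell(x-y)|$ for all $x,y\in D$.

The set $R_0=\{x\in R\mid0\leq\ell(x)<K\}$ is a union of at most $LKQ^{\dim U}$ cosets of $QU_\Z$. Hence there are at most $J_0=|A|^{LKQ^{\dim U}}$ distinct colorings of $R_0$ of the form $x\mapsto c_{x+iQg}$ with $i\in\Z$. Choose $0\leq i<j\leq J_0$ that give the same coloring, and put $h=(j-i)Qg$.

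Let $c'$ be the coloring of $R$ with period $h$ that agrees with $c$ where $iQ\leq\ell<jQ$. For $x\in R$ with $jQ\leq\ell(x)<jQ+K$ we have $c_x=c_{x-h}$. By induction on $\ell(x)$, the colorings $c'$ and $c$ therefore agree wherever $iQ\leq\ell<jQ+K$. Every window can be moved into this range by a multiple $\gamma$ of $h$. Finally, $c'$ is $QU_\Z$-periodic and has period $h$, so we can take $J=J_0!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
We apply Theorem~\ref{thm:structure}. Suppose first that $c$ agrees with a crystal $e$ on a ball of radius $1+\eps$. Every point of $\R^d$ is within $\eta/2$ of the group of periods of $e$. Since a window lies in a ball of radius $1$, some element of that group moves it into the ball where $e$ and $c$ agree. Hence $\Patt{e}\subseteq\Patt{c}$, and (b) holds.

Suppose now that $c$ is laminated, with data $H$, $\nu$, $\mathcal U$ and $N$. Choose $M\geq1$ such that $MH_\Z\subseteq U_\Z+U'_\Z$ for all distinct $U,U'\in\mathcal U$. Call a layer \emph{solid} if $c$ is $NMH_\Z$-periodic on it. On a layer that is not solid, $c$ is $NU_\Z$-periodic for exactly one $U\in\mathcal U$, which we call the \emph{grain} of the layer. Two non-solid layers whose values of $\nu$ differ by at most $6/5$ lie in a common slab, so they have the same grain.

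List the non-solid layers by increasing value of $\nu$, and cut the list wherever the grain changes. We call the union of the layers in one piece a \emph{run}. Consecutive runs have different grains and are more than $6/5$ apart. A window has diameter less than $2$. So it meets at most two runs, and if it meets two, then their grains differ.

Assume that the number of layers in a run is infinite for some run, or is unbounded over the runs. Then for some $U\in\mathcal U$, the configuration $c$ is $NMU_\Z$-periodic on sets $\{x\in\Z^d\mid s\leq\nu(x)\leq s'\}$ with $s'-s$ arbitrarily large. A limit of suitable translates of $c$ is $NMU_\Z$-periodic everywhere, and (a) holds.

Otherwise every run has at most $L$ layers, for some $L$. Put $Q=NM^2$. Apply Lemma~\ref{lem:closing} to each run, with $U$ its grain and $W=H$. Define a configuration $c'$ by using the resulting colorings on the runs and keeping $c$ on the solid layers. Since $\mathcal U$ is finite, $c'$ is $Q'H_\Z$-periodic for some $Q'\geq1$.

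We claim that $\Patt{c'}\subseteq\Patt{c}$. If a window meets no run, then $c'=c$ on it. If it meets one run, the vector $\gamma$ from Lemma~\ref{lem:closing} gives $c'_y=c_{y+\gamma}$ on the whole window, because $\gamma$ also preserves the colors of the solid layers. Suppose that it meets two runs, with grains $U\neq U'$ and vectors $\gamma_1,\gamma_2\in QH_\Z$. By the choice of $M$ we can write
\[
\gamma_1-\gamma_2=u'-u\qquad\text{with }u\in NMU_\Z,\ u'\in NMU'_\Z .
\]
Put $\gamma=\gamma_1+u=\gamma_2+u'\in NMH_\Z$. Translation by $u$ preserves $c$ on the first run, translation by $u'$ preserves $c$ on the second, and translation by $\gamma$ preserves $c$ on the solid layers. So again $c'_y=c_{y+\gamma}$ on the whole window. This proves the claim.

Finally, apply Lemma~\ref{lem:closing} to $c'$, with $U=H$, $W=\R^d$, $R=\Z^d$ and $Q'$ in place of $Q$. We obtain a fully periodic configuration $e$ with $\Patt{e}\subseteq\Patt{c'}\subseteq\Patt{c}$, and (b) holds.
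\end{proof}

\section{Stretching Wang tilings}\label{sec:stretching}

We prove Theorem~\ref{thm:construction}. Superimposing planar aperiodic tilings in several coordinate planes is a standard way to exclude all periods. We arrange them so that a single window sees variation in only three coordinates. As in the recoding of~\cite{karimoutot}, each tile is spread over a region about as large as the window.

Let $T$ be a Wang tile set and let $a,b\geq1$. The \emph{$(a,b)$-stretch} of a tiling $t$ by $T$ is the planar configuration
\[
(x,y)\longmapsto\bigl(t(\lfloor x/a\rfloor,\lfloor y/b\rfloor),\ [a\mid x],\ [b\mid y]\bigr),
\]
where each bracket is $1$ if the divisibility holds and $0$ otherwise. Let $X_T(a,b)$ be the set of all translates of these configurations.

\begin{lemma}\label{lem:stretch}
A planar configuration belongs to $X_T(a,b)$ if all its $(a+1)\times(b+1)$ patterns appear in elements of $X_T(a,b)$. If $T$ is aperiodic, then no element of $X_T(a,b)$ has a period.
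\end{lemma}
\begin{proof}
The patterns force the first bit to be constant on columns, and equal to $1$ on exactly one of any $a$ consecutive columns. The same holds for the second bit and the rows, with $b$ in place of $a$. So the bits cut the plane into $a\times b$ blocks. Any two adjacent cells lie in a common pattern. Hence the tile is constant on each block, and the tiles of adjacent blocks match.

A period must preserve both bits. It therefore has the form $(ai,bj)$, and $(i,j)$ is then a period of the underlying tiling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Fix an aperiodic Wang tile set $T$, and put $m_i=n_i-1\geq1$. Let $T'=T\times\{5,6,\dots,2k\}$, where the second component is a \emph{label}. Extend the side colors so that labels are constant along columns and increase cyclically from left to right, with $2k$ followed by $5$. Then $T'$ is aperiodic. The labels of consecutive columns have opposite parities, and every label occurs in every tiling.

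Choose tilings $t'$ by $T'$ and $t$ by $T$. We define a configuration $c$ with two tracks. At a cell $x\in\Z^d$:
\begin{itemize}
\item the first track holds the value at $(x_1,x_2)$ of the $(m_1,m_2)$-stretch of $t'$;
\item if the label there is $2i$, where $3\leq i\leq k$, the second track holds the value at $(x_2,x_i)$ of the $(m_2,m_i)$-stretch of $t$; if the label is odd, the second track is blank.
\end{itemize}
Let $P=\Patt{c}$. Clearly $c\in\Valid{P}$.

We count the patterns. A window $x+D$ meets exactly two consecutive columns of blocks of the first track, so it sees exactly one even label $2i$. Its first track is determined by $x_1\bmod m_1$, by $x_2\bmod m_2$, by a label, and by four tiles of $T$. Given these data, its second track is determined by $x_i\bmod m_i$ and four more tiles of $T$. Therefore
\[
|P|\leq(2k-4)\,|T|^8\,m_1m_2m_k ,
\]
and we can take $C=2|T|^8$.

Now let $e\in\Valid{P}$, and let $u$ be a period of $e$. All sides of $D$ are at least $2$, so any two adjacent cells lie in a common window. Hence the first track of $e$ depends only on $(x_1,x_2)$. By Lemma~\ref{lem:stretch} it is an element of $X_{T'}(m_1,m_2)$, and so $u_1=u_2=0$.

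Let $3\leq i\leq k$, and fix a value of $x_1$ at which the label of $e$ is $2i$. On the cells with this first coordinate, the allowed patterns force the second track to depend only on $(x_2,x_i)$. They also force its $n_2\times n_i$ patterns to appear in $X_T(m_2,m_i)$. By Lemma~\ref{lem:stretch} this track is an element of $X_T(m_2,m_i)$. Since $u_1=0$, it is invariant under translation by $(u_2,u_i)$, and hence $u_i=0$.
\end{proof}

\section{Conclusions}

We have determined, up to a factor depending only on the dimension, how many cubic patterns a local rule must allow in order to exclude all periods. The answer is $n^3$ in every dimension $d\geq3$. Below this threshold, every non-empty SFT contains either a fully periodic configuration or one that is essentially planar.

The planar possibility is real. Take an aperiodic $T$ and extend the configurations of $X_T(n-1,n-1)$ constantly in the other $d-2$ directions. The resulting SFT is defined by at most $|T|^4n^2$ cubic patterns, which is below $\kappa_dn^3$ for large $n$. None of its elements has $d-1$ independent periods. So the number $d-2$ in Corollary~\ref{cor:periodic} cannot be increased, and alternative (a) of Theorem~\ref{thm:periodic} cannot be omitted. The same encoding applies to an arbitrary tile set if we allow the patterns coming from all correctly matched $2\times2$ blocks. It shows that the domino problem remains undecidable below the threshold, so the decidability result of~\cite{karimoutot} has no counterpart here.

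We have not determined the best constants. Our method needs periods that are much shorter than the window, and it does not reach the exact volume. In particular, we leave open whether every non-empty three-dimensional SFT with at most $n_1n_2n_3$ allowed box patterns contains a periodic configuration. By Corollary~\ref{cor:threshold}(c), three is the only dimension above two in which the exact analogue of the planar theorem can hold. For $d\geq4$ and boxes of very unequal sides, it also remains to locate $\mu(D)$ between the orders $n_1n_2n_3$ and $n_1n_2n_d$.

\begin{thebibliography}{99}

\bibitem{berger} R.~Berger. The undecidability of the domino problem. \emph{Mem. Amer. Math. Soc.} 66, 1966.

\bibitem{cassaigne} J.~Cassaigne. Subword complexity and periodicity in two or more dimensions. In \emph{Developments in Language Theory (Aachen, 1999)}, World Scientific, pages 14--21.

\bibitem{collegaribaldi} C.~F. Colle and E.~Garibaldi. A modular structure theorem for minimal periodic decompositions and periodicity of configurations with $P_\eta(4,n)\leq4n$. arXiv:2606.10193, 2026.

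\bibitem{culikkari} K.~Culik II and J.~Kari. An aperiodic set of Wang cubes. \emph{J. Universal Comput. Sci.} 1:675--686, 1995.

\bibitem{cyrkra} V.~Cyr and B.~Kra. Nonexpansive $\Z^2$-subdynamics and Nivat's conjecture. \emph{Trans. Amer. Math. Soc.} 367:6487--6537, 2015.

\bibitem{ekm} C.~Epifanio, M.~Koskas and F.~Mignosi. On a conjecture on bidimensional words. \emph{Theoret. Comput. Sci.} 299:123--150, 2003.

\bibitem{finewilf} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.} 16:109--114, 1965.

\bibitem{greenfeldtao} R.~Greenfeld and T.~Tao. A counterexample to the periodic tiling conjecture. \emph{Ann. of Math.} 200:301--363, 2024.

\bibitem{karisurvey} J.~Kari. Low-complexity tilings of the plane. arXiv:1905.04183, 2019.

\bibitem{karimoutot} J.~Kari and E.~Moutot. Decidability and periodicity of low complexity tilings. arXiv:1904.01267; extended version of a paper in STACS 2020.

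\bibitem{kariszabados} J.~Kari and M.~Szabados. An algebraic geometric approach to Nivat's conjecture. \emph{Inform. and Comput.} 271:104481, 2020.

\bibitem{lagariaspleasants} J.~C. Lagarias and P.~A.~B. Pleasants. Repetitive Delone sets and quasicrystals. \emph{Ergodic Theory Dynam. Systems} 23:831--867, 2003.

\bibitem{nivat} M.~Nivat. Invited talk at ICALP, Bologna, 1997.

\bibitem{quaszamboni} A.~Quas and L.~Zamboni. Periodicity and local complexity. \emph{Theoret. Comput. Sci.} 319:229--240, 2004.

\bibitem{sandertijdeman} J.~W. Sander and R.~Tijdeman. The complexity of functions on lattices. \emph{Theoret. Comput. Sci.} 246:195--225, 2000.

\end{thebibliography}

\end{document}
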